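# Bounded ratios of minors of totally positive matrices are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** A ratio of products of minors is bounded on totally positive matrices exactly when the corresponding tropical inequality holds. A conjecture going back to Fallat, Gekhtman and Johnson asserts that every bounded ratio is bounded by 1. We disprove it, even for principal minors. We then show that every subtraction-free rational function is the exact upper envelope of a ratio of minors. It follows that every positive real algebraic number is an optimal bounding constant, and that the multiplicative inequalities among minors of a fixed large matrix are not finitely generated. Deciding boundedness is coNP-complete, and deciding a multiplicative inequality is complete for the universal theory of the reals.

## 1. Introduction

Let $\mathrm{TP}_n$ be the set of real $n\times n$ matrices all of whose minors are positive. A *ratio* is a quotient of two products of minors, viewed as a function on $\mathrm{TP}_n$.

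Gaubert and Niv [GN] showed that the valuations of totally positive matrices over Puiseux series are exactly the Monge matrices. They emphasized the principle that tropical properties have weaker or approximate counterparts over fields. When all minors are considered, the valid tropical linear inequalities correspond exactly to the bounded ratios [SG, BK].

Fallat and Johnson [FJ] posed the problem of describing the bounded ratios. Two long-standing conjectures say that nothing is lost in passing from the tropical inequality to the real one; see [FJ, FGJ, BF, SG] and [GGS, Conjectures 1.3 and 1.5].

**Conjecture A.** Every bounded ratio is at most 1.

**Conjecture B.** Every bounded ratio is *subtraction-free*: its denominator minus its numerator has nonnegative coefficients in the face weights of the standard planar network.

Conjecture B implies Conjecture A.

### Previous results

Conjecture A is known in the following cases:

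- ratios with two minors in the numerator and two in the denominator [FGJ, Sk, BF];
- principal minors for $n\le5$ [FGJ];
- all ratios for $n\le3$ [Sk, BF];
- all ratios for $n=4$, and the analogue for full-rank cluster algebras of finite type, by Gekhtman, Greenberg and Soskin [GGS].

Soskin and Gekhtman [SG] proved that the bounded ratios form a polyhedral cone. They disproved a stronger conjecture on factorization into primitive ratios, but their examples satisfy both A and B.

Optimal constants above 1 are known for positive definite matrices [HJ, BB] and for Lorentzian matrices [HHSW]. Boege and Bouthat [BB] showed that the cone of valid inequalities for positive definite matrices is not polyhedral.

### New results

**Theorem 1.** *Conjectures A and B are false.*

*(a) There is an explicit ratio on $\mathrm{TP}_{450}$ whose supremum is $4^{\kappa}$, where $\kappa=2^{62}$.*

*(b) For some $n$ there is a bounded ratio of principal minors on $\mathrm{TP}_n$ whose supremum exceeds 1.*

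We have not optimized the size. The least $n$ for which Conjecture A fails lies between 5 and 450.

A *formula* is a rooted tree with leaves $1,x_1,\dots,x_d$ whose internal nodes are binary sums, binary products and reciprocals. Formulas define exactly the quotients of nonzero polynomials with nonnegative integer coefficients.

**Theorem 2 (universality).** *Given formulas $F_1,\dots,F_l$ in $x_1,\dots,x_d$, there are an integer $n$ and ratios $\xi=(\xi_1,\dots,\xi_d)$ and $R_1,\dots,R_l$ on $\mathrm{TP}_n$ such that:*

*(i) $R_i(A)\le F_i(\xi(A))$ for all $A\in\mathrm{TP}_n$ and all $i$;*

*(ii) for every $x\in\mathbb R_{>0}^d$ there is a sequence in $\mathrm{TP}_n$ along which $\xi\to x$ and $R_i\to F_i(x)$ for all $i$.*

*In particular $\sup R_i=\sup F_i$. The ratios, written as lists of minors, can be computed in polynomial time.*

**Corollary 3.**

*(a) The suprema of bounded ratios, over all $n$, are exactly the positive real algebraic numbers.*

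*(b) For all large $n$, the cone of real exponent vectors $(\alpha_{I,J})$ with $\prod(\det A_{I,J})^{\alpha_{I,J}}\le1$ on $\mathrm{TP}_n$ is not semialgebraic. No finite set of valid inequalities $R\le1$ generates all the others by products and roots.*

*(c) There is a ratio $R\le 1$ no positive power of which is subtraction-free.*

**Theorem 4.** *Given a ratio as two lists of minors, deciding whether it is bounded is coNP-complete. Deciding whether it is at most 1 is $\forall\mathbb R$-complete.*

Thus, unless $\mathrm{NP}=\mathrm{coNP}$, the Fallat–Johnson problem has no solution that gives each bounded ratio a short, efficiently checkable certificate.

### The idea

Put $H(t)=(1+t)^2/t$. Tropically, $\log H(t)$ is $|\log t|$, which vanishes at $t=1$. Over the reals, $H(1)=4$. Khintchine's inequality produces a bounded expression with more factors $H$ in its numerator than in its denominator. This expression exceeds 1 when all the arguments equal 1.

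Sections 3 and 4 show how to realize such expressions by minors. They use only the three-term Plücker relation and a family of explicit matrices.

## 2. Preliminaries

For a real $k\times N$ matrix, let $[I]$ be the maximal minor on the column set $I$, with columns in increasing order. Juxtaposition denotes union. A matrix of rank $k$ is *positive* if all $[I]>0$, and *nonnegative* if all $[I]\ge0$. A *Plücker ratio* is a Laurent monomial of degree zero in the $[I]$. We use three standard facts.

**(P1)** Row spaces of positive $k\times N$ matrices correspond bijectively to totally positive $k\times(N-k)$ matrices $A$ [Po, Proposition 3.10; GN, §7.1]. Up to a common positive factor,
$$\det A_{I,J}=\big[\{k+1-i: i\notin I\}\cup\{k+j:j\in J\}\big].$$
A totally positive matrix extends to a square one by appending rows or columns with sufficiently fast growing entries. So it suffices to construct Plücker ratios, and to take $n=\max(k,N-k)$.

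**(P2)** Every nonnegative matrix is a limit of positive ones. Indeed, multiply it on the right by the totally positive matrix $(\varepsilon^{(i-j)^2})$, apply Cauchy–Binet, and let $\varepsilon\to0$.

**(P3)** For $a<b<c<d$ outside a set $K$ of size $k-2$,
$$[Kac][Kbd]=[Kab][Kcd]+[Kad][Kbc].$$

Call a positive function $f$ on $k$-subsets a *Monge function* if, for all such $K,a,b,c,d$,
$$f(Kac)f(Kbd)\ \ge\ \max\{f(Kab)f(Kcd),\ f(Kad)f(Kbc)\}.\tag{1}$$
By (P3), the maximal minors of a positive matrix form a Monge function.

We also need the function
$$\varphi(t)=\log\big(H(e^t)/4\big)=2\log\cosh(t/2).$$
It is even and convex, and $\varphi(0)=0$. The function $t\mapsto\varphi(\sqrt t)$ is concave, because $\tanh(t)/t$ decreases. Since $\varphi(1)>1/5$, these properties give
$$\varphi(ct)\ge c\,\varphi(t)\quad(c\ge1),\qquad \varphi(t)\ge\tfrac15\min(t,t^2)\quad(t\ge0).\tag{2}$$

Finally, let $Z=\sum\varepsilon_i\eta_i$, where $\eta$ is a real vector and the $\varepsilon_i$ are independent uniform signs. Then $\mathbb EZ^4\le3(\mathbb EZ^2)^2$, so Hölder's inequality gives Khintchine's inequality in the form
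$$\mathbb E|Z|\ge\|\eta\|_2/\sqrt3.\tag{3}$$

## 3. Model matrices

### Blocks

A *block* is a nonnegative matrix with $k\ge2$ rows and the following structure. Its first column $\alpha$ is nonzero, and its last column is called $\beta$. The other columns are divided into $k-1$ nonempty groups of consecutive columns. A *choice* $J$ consists of one column from each group, and we require $[J\beta]=1$ for every choice. The *signal* of $J$ is $\sigma(J)=[\alpha J]$.

We build blocks in three ways. The last two are the familiar amalgamation and bridge operations on nonnegative Grassmannians.

**Lines.** For $0\le a_1\le\dots\le a_m$, the block $\mathrm L(a_1,\dots,a_m)$ has columns $(1,0),(1,a_1),\dots,(1,a_m),(0,1)$. Its signals are the $a_i$.

**Products.** Let $G,G'$ be blocks with $k,k'$ rows. After row operations of determinant 1, we may assume that $\beta$ is the last standard basis vector and $\alpha'$ is the first. Place $G$ in the first $k$ coordinates of $\mathbb R^{k+k'-1}$ and $G'$ in the last $k'$.

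The block $GG'$ consists of the columns of $G$ other than $\beta$, followed by those of $G'$ other than $\alpha'$. For column sets $I,I'$ from the two factors, block triangularity gives
$$[II']=\begin{cases}[I]_G\,[\alpha'I']_{G'}&\text{if }|I|=k,\\ [I\beta]_G\,[I']_{G'}&\text{if }|I|=k-1,\\0&\text{otherwise.}\end{cases}\tag{4}$$
Hence $GG'$ is a block, and its signals are the products $\sigma(J)\sigma'(J')$.

**Increments.** The block $1+G$ is obtained by replacing $\alpha$ with $\alpha+(-1)^{k-1}\beta$. For $\beta\notin I$ this changes $[\alpha I]$ to $[\alpha I]+[I\beta]$. It changes no other minor. The new signals are $1+\sigma(J)$.

### Frames

Let $G_1,\dots,G_m$ be blocks with positive signals, and let $\lambda_0>0$. Form the product $\mathrm L(1)G_1\cdots G_m$, and let $k$ be its number of rows. Call its first two columns $p,q$ and its last column $r$. Append the column $s=r+(-1)^{k-1}\lambda_0p$. We call the result a *frame*.

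A frame is nonnegative, because $[Is]=[Ir]+\lambda_0[pI]$, where a term with a repeated column is zero. Let $J=(J_1,\dots,J_m)$ be a choice in $G_1,\dots,G_m$, and put $\sigma(J)=\prod\sigma_i(J_i)$. By (4),
$$[pqJ]=\sigma(J),\quad [qJr]=[pJr]=[pJs]=1,\quad [Jrs]=\lambda_0,\quad[qJs]=1+\lambda_0\sigma(J).\tag{5}$$

Now keep the column labels and groups, but let $f$ be an **arbitrary** Monge function. Define
$$X(J)=\frac{f(pqJ)}{f(qJr)},\qquad \Lambda(J)=\frac{f(Jrs)}{f(pJs)},\qquad Y=X\Lambda,\qquad S(J)=\frac{f(pJr)f(qJs)}{f(pJs)f(qJr)}.$$
By (1), $S\ge\max(1,Y)$. If $f$ is given by the minors of a positive matrix, then $S=1+Y$ by (P3).

Order the choices coordinatewise. Let $o$ be the least and $\bar o$ the greatest. Let $J^{(i)}$ agree with $J$ in block $i$ and with $o$ elsewhere, and put $X_i(J_i)=X(J^{(i)})/X(o)$.

**Lemma 5.** *For every Monge function, $X$ is nondecreasing. There is a degree-zero Laurent monomial $B_0$ in the values of $f$, with $O(m)$ factors, such that for every Monge function and every choice $J$,*
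$$B_0^{-1}\le\frac{Y(J)}{Y(o)\prod_iX_i(J_i)}\le B_0 .$$
*On the minors of a frame, all factors of $B_0$ are nonzero and $B_0=1$.*

*Proof.* Let $b<c$ lie in one group, and let $K$ consist of $q$ and the chosen columns of the other groups. Applying (1) to $p<b<c<r$ gives
$$f(Kpc)/f(Kcr)\ge f(Kpb)/f(Kbr).$$
So $X$ is nondecreasing. The same argument with $s$ in place of $q$ shows that $\Lambda$ is nonincreasing.

Let $g(J)$ be either $f(pqJ)$ or $f(qJr)$. Apply (1) with $a,b$ in one group and $c,d$ in a later one. This shows that $\log g$ has increasing differences in every pair of coordinates, so it is supermodular. Put
$$D_g(J)=\frac{g(J)\,g(o)^{m-1}}{\prod_i g(J^{(i)})}.$$
Raising a coordinate in block $i$ increases $\log g(J)$ at least as much as it increases $\log g(J^{(i)})$. So $D_g$ is nondecreasing, and $1=D_g(o)\le D_g(J)\le D_g(\bar o)$.

Call the two resulting functions $D_{pq}$ and $D_{qr}$. The quotient in the lemma equals
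$$\frac{D_{pq}(J)}{D_{qr}(J)}\cdot\frac{\Lambda(J)}{\Lambda(o)}.$$
We may therefore take $B_0=D_{pq}(\bar o)D_{qr}(\bar o)\Lambda(o)/\Lambda(\bar o)$. The last assertion follows from (5). ∎

## 4. The transfer principle

Consider the following independent positive variables:

- one variable $\lambda$;
- $\nu$ variables called *registers*;
- $\gamma$ triples $(u,u',w)$ called *gates*.

At each gate put
$$y=uu'/w,\qquad z=1+y.$$

An *admissible monomial* is a product, possibly empty, that uses each register at most once and uses at most one factor from $\{u,u',w,z\}$ at each gate. An *admissible function of length $L$* is a product of $L$ factors. Each factor is a variable, a $z$, an expression $1+\lambda M$ with $M$ an admissible monomial, or the reciprocal of one of these.

For example, $H(y)=z^2w/(uu')$ and $H(\lambda M)$ are admissible functions.

**Proposition 6.** *Let $k=2+2\nu+2\gamma$ and $N=4+4\nu+5\gamma$. On positive $k\times N$ matrices there are a tuple $\theta$ of Plücker ratios, one for each variable, and a Plücker ratio $B\ge1$, with the following properties.*

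*(a) For every admissible function $\Phi$ of length $L$ there is a Plücker ratio $R$, computable in polynomial time, such that*
$$B^{-2L}\,\Phi(\theta)\le R\le\Phi(\theta).$$

*(b) Let $\pi$ assign positive values to the variables, with $w\ge\max(u,u')$ at every gate. Then there is a sequence of positive matrices along which*
$$\theta\to\pi,\qquad B\to\prod_{\rm gates}(1+1/u)(1+1/u')(1+1/w).$$

*Proof.* We use the column labels of a frame with one block for each register and one for each gate. For $\pi$ as in (b), the blocks are
$$\mathrm L(1,1+v)\,\mathrm L(1,1+1/v)\ \text{ for a register }v,\qquad 1+\mathrm L(0,y,u)\,\mathrm L(1,w/u)\ \text{ for a gate.}$$
The hypothesis on $\pi$ gives $y\le u$ and $1\le w/u$, so these are blocks. Take $\lambda_0=\lambda/\prod_v(1+1/v)$, and call this frame $V_\pi$.

We now define $\theta$ and $B$ on an arbitrary positive matrix. We denote each coordinate of $\theta$ by the name of its variable.

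*Registers.* A register block $i$ has two groups, each with a low and a high column. Define
$$v=\frac{X_i(\mathrm{high},\mathrm{low})}{X_i(\mathrm{low},\mathrm{high})},\qquad \lambda=Y(o)\prod_{\text{registers }i}X_i(\mathrm{low},\mathrm{high}).$$

*Gates.* Fix a gate block $i$, with groups $P_0<P_1<P_2$ and $Q_1<Q_2$. Let $K$ consist of $q$ and the least choices in all other blocks. Write $\langle abc\rangle=[Kabc]$. For $a,b\in\{1,2\}$ put
$$\omega_{ab}=\frac{\langle pQ_br\rangle\langle P_0P_aQ_b\rangle}{\langle pP_0Q_b\rangle\langle P_aQ_br\rangle},$$
and define $u=\omega_{21}$, $u'=\omega_{12}$, $w=\omega_{22}$. Relation (P3) for $p<P_0<P_a<r$, with common columns $KQ_b$, says that
$$X_i(P_a,Q_b)=X_i(P_0,Q_b)\,(1+\omega_{ab}).\tag{6}$$
In particular, $1+\omega_{ab}$ is a Plücker ratio. Define four more Plücker ratios:
$$C_1=\frac{\langle P_0P_1Q_1\rangle\langle P_0P_2Q_2\rangle}{\langle P_0P_1Q_2\rangle\langle P_0P_2Q_1\rangle},\qquad C_2=\frac{\langle P_1Q_1r\rangle\langle P_2Q_2r\rangle}{\langle P_1Q_2r\rangle\langle P_2Q_1r\rangle},$$
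$$C_3=X_i(P_0,Q_2),\qquad C_4=(1+1/u)(1+1/u')(1+1/w).$$
All four are at least 1. For $C_1$ and $C_2$ this is (1), and for $C_3$ it is Lemma 5.

Cancellation gives $\omega_{11}\omega_{22}/(\omega_{12}\omega_{21})=C_1/C_2$. Thus $\omega_{11}=yC_1/C_2$, and (6) gives the following values.

| Choice | Value of $X_i$ | Target |
|---|---|---|
| $(P_0,Q_1)$ | $1$ | $1$ |
| $(P_1,Q_1)$ | $1+yC_1/C_2$ | $z$ |
| $(P_2,Q_1)$ | $1+u$ | $u$ |
| $(P_1,Q_2)$ | $C_3(1+u')$ | $u'$ |
| $(P_2,Q_2)$ | $C_3(1+w)$ | $w$ |

Each value is within a factor $C_1C_2C_3C_4$ of its target. Put
$$B=B_0\prod_{\rm gates}C_1C_2C_3C_4.$$

*Proof of (a).* An admissible monomial $M$ determines a choice $J_M$. At a register, take (high, low) if the register occurs in $M$, and (low, high) otherwise. At a gate, take the row of the table whose target is the factor contributed by that gate.

By Lemma 5 and the table, $Y(J_M)$ is within a factor $B$ of $\lambda M$. Hence the Plücker ratio $S(J_M)=1+Y(J_M)$ is within a factor $B$ of $1+\lambda M$.

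In $\Phi(\theta)$, replace each factor $1+\lambda M$ by $S(J_M)$ and each factor $z$ by $X_i(P_1,Q_1)$. The result is a Plücker ratio within a factor $B^L$ of $\Phi(\theta)$. Divide it by $B^L$ to obtain $R$. This ratio has $O(L(\nu+\gamma+1))$ factors.

*Proof of (b).* In $V_\pi$, the least choice in each block has signal 1. By (4), each $\langle abc\rangle$ therefore equals the corresponding minor of the gate block, with $p,r$ read as $\alpha,\beta$.

Write $(s_0,s_1,s_2)=(0,y,u)$ and $(t_1,t_2)=(1,w/u)$. The columns of the gate block are
$$\alpha=(1,0,1),\quad P_a=(1,s_a,0),\quad Q_b=(0,1,t_b),\quad\beta=(0,0,1).$$
So $\langle pQ_br\rangle=\langle pP_0Q_b\rangle=\langle P_aQ_br\rangle=1$ and $\langle P_0P_aQ_b\rangle=s_at_b$. It follows that $\omega_{ab}=s_at_b$ and $C_1=C_2=C_3=1$.

Together with (5) and Lemma 5, this shows that $\theta(V_\pi)=\pi$ and $B(V_\pi)=\prod C_4$. Every minor occurring in $\theta$ or $B$ is nonzero at $V_\pi$. Now apply (P2). ∎

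## 5. The counterexample

Take 64 gates $(u_i,u_i',w_i)$ and 128 registers $c_i,c_i'$. For $\varepsilon\in\{\pm1\}^{64}$, define the admissible monomials
$$M_\varepsilon=\prod_{\varepsilon_i=1}u_ic_i,\qquad M'_\varepsilon=\prod_{\varepsilon_i=1}u'_ic'_i\prod_{\varepsilon_i=-1}w_ic_ic'_i .$$
They satisfy
$$\frac{M_\varepsilon M'_\varepsilon}{M_{-\varepsilon}M'_{-\varepsilon}}=\prod_iy_i^{\varepsilon_i}.\tag{7}$$
Define the admissible function
$$\Gamma=\frac{\prod_{i=1}^{64}H(y_i)^{9\cdot2^{56}}}{\prod_\varepsilon H(\lambda M_\varepsilon)H(\lambda M'_\varepsilon)} .$$

**Lemma 7.** *We have $\Gamma\le4^\kappa$, where $\kappa=2^{62}$. For every $T>0$, equality holds at*
$$\lambda=1,\qquad u_i=u_i'=T,\qquad w_i=T^2,\qquad c_i=c_i'=1/T.\tag{8}$$

*Proof.* There are $9\kappa$ factors $H$ in the numerator and $8\kappa$ in the denominator. At (8), all of them equal 4. This proves the equality.

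In general, put $\eta_i=\log y_i$. Let $a$ be the mean of the 64 numbers $\varphi(\eta_i)$. Let $b$ be the mean of the $2^{65}$ numbers $\varphi(\log(\lambda M_\varepsilon))$ and $\varphi(\log(\lambda M'_\varepsilon))$. Then
$$\log\Gamma=\kappa(\log4+9a-8b).$$

Since $\varphi$ is even and convex, (7) shows that the mean of the four terms indexed by $\pm\varepsilon$ is at least $\varphi(Z/4)$, where $Z=\sum\varepsilon_i\eta_i$. Therefore
$$b\ \ge\ \mathbb E\,\varphi(Z/4)\ \ge\ \varphi\Big(\frac{\|\eta\|_2}{4\sqrt3}\Big)\ \ge\ \frac2{\sqrt3}\,\varphi\Big(\frac{\|\eta\|_2}{8}\Big)\ \ge\ \frac2{\sqrt3}\,a.$$
The second step uses Jensen's inequality and (3). The third uses (2). The fourth uses the concavity of $\varphi(\sqrt t)$, since $\|\eta\|_2/8$ is the root mean square of the $\eta_i$. As $2/\sqrt3>9/8$ and $a\ge0$, we get $9a\le8b$. ∎

**Proof of Theorem 1(a).** Apply Proposition 6 to $\Gamma$. The resulting ratio satisfies $R\le4^\kappa$ on all positive matrices. Apply part (b) at the points (8) and let $T\to\infty$. The limiting value of $B$ tends to 1, so $\sup R=4^\kappa$. Here $k=386$ and $N-k=450$. ∎

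## 6. Proof of Theorem 2

We treat one formula $F$. For several formulas, use the same construction with disjoint auxiliary variables, sharing only $\lambda$ and the inputs.

We will construct an admissible function $\Phi\le F(x)$ for which equality is attained. There are three steps: encode $F$ by equations, cancel the first-order effect of violating them, and penalize the remaining error.

### Step 1: encoding a formula

Start with registers $x_1,\dots,x_d$. For an admissible monomial $M$, the operation $\operatorname{inv}(M)$ creates a new register $v$ and records the admissible monomial $\rho=vM$ as an *error*. Thus $v=\rho/M$ identically.

Assign a new register to each node of $F$, working upward from the leaves. Below, $a,b$ are the registers of the children.

- For a leaf $1$, use $\operatorname{inv}(1)$.
- For a leaf $x_i$, use $\operatorname{inv}(\operatorname{inv}(x_i))$.
- For a reciprocal, use $\operatorname{inv}(a)$.
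- For a product, use $\operatorname{inv}(\operatorname{inv}(ab))$.
- For a sum, create a gate and the registers $\bar u=\operatorname{inv}(u)$, $\bar u'=\operatorname{inv}(u')$, $\bar a=\operatorname{inv}(a)$, with errors $\rho_1,\rho_2,\rho_3$. Record the further error $\rho_4=w\bar u\bar u'\bar ab$. Use $\operatorname{inv}(\operatorname{inv}(za))$, with errors $\rho_5,\rho_6$.

At a sum, $y=\rho_1\rho_2\rho_3\rho_4^{-1}b/a$. So the register of the node equals
$$\frac{\rho_6}{\rho_5}\Big(a+\frac{\rho_1\rho_2\rho_3}{\rho_4}\,b\Big).$$
Hence the root register $v_F$ is identically equal to $\tilde F(x,\rho)$. Here $\tilde F$ is obtained from $F$ by inserting each error exactly once, as a factor $\rho_j^{\epsilon_j}$ with $\epsilon_j=\pm1$.

### Step 2: cancelling first-order errors

Fix an error $\rho_j$ from Step 1, and consider the sum nodes above its position in $\tilde F$. At the $i$-th such node, let $\tau_i(x)$ be the summand not containing $\rho_j$ divided by the summand containing it, with all errors set to 1. The chain rule gives
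$$\frac{\partial\log\tilde F}{\partial\log\rho_j}\Big|_{\rho=1}=\epsilon_j\prod_i(1+\tau_i)^{-1}.\tag{9}$$

If there are no such nodes, put $K_j=\rho_j^{-\epsilon_j}$. Otherwise, consider the formula
$$\mu_j(x)=\Big(\sum_i\tau_i\prod_{i'<i}(1+\tau_{i'})\Big)^{-1}.$$
It has polynomial size and satisfies $\mu_j/(1+\mu_j)=\prod_i(1+\tau_i)^{-1}$. Encode $\mu_j$ as in Step 1, using fresh auxiliary variables. This gives a register $m_j$ and some new errors. Put
$$K_j=\Big(\frac{1+\lambda m_j}{1+\lambda m_j\rho_j}\Big)^{\epsilon_j}.$$
This function is admissible because $m_j$ does not occur in $\rho_j$.

Let $\Psi=v_F\prod_jK_j$, where $j$ ranges only over the errors of Step 1. Then $\Psi$ is given by a formula in $x$, $\lambda$ and all the errors, old and new. Regard these arguments as independent.

If the old errors all equal 1, the formula equals $F(x)$, whatever the values of $\lambda$ and the new errors. At the point where $\lambda$ and all errors equal 1, we have
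$$\frac{\partial\log K_j}{\partial\log\rho_j}=-\epsilon_j\prod_i(1+\tau_i)^{-1},$$
which cancels (9). So at that point, all first derivatives of $\log\Psi$ with respect to $\lambda$ and the errors vanish.

### Step 3: penalizing the remaining error

List all the errors as $\rho_1,\dots,\rho_e$. Put $t_0=\lambda$ and $t_j=\lambda\rho_j$, and let $\eta_j=\log t_j$. Substituting $\rho_j=t_j/t_0$ expresses $\Psi$ as a formula in $(x,t)$. Its number of leaves, $D$, is polynomial in the size of $F$.

By induction on formulas, $\Psi=P(x,t)/Q(x,t)$, where $P,Q$ have nonnegative coefficients and degree at most $D$. Fix $x$ and $\eta$, put $h=\|\eta\|_\infty$, and define
$$g(s)=\log P(x,\exp(s\eta))-\log Q(x,\exp(s\eta))-\log F(x).$$
Step 2 gives $g(0)=g'(0)=0$.

The first two derivatives of $\log P(x,\exp(s\eta))$ are the mean and variance of a random variable bounded in absolute value by $Dh$. The same holds for $Q$. Hence $|g'|\le2Dh$ and $g''\le D^2h^2$, uniformly in $x$. By (2),
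$$\log\frac{\Psi}{F(x)}=g(1)\le2D^2\min(h,h^2)\le10D^2\varphi(h).\tag{10}$$

Take a copy of $\Gamma$ that shares only $\lambda$ with the variables used so far, and define
$$\Phi=\Psi\cdot\Bigg(\prod_{j=0}^e\frac{\Gamma}{H(t_j)^\kappa}\Bigg)^{10D^2}.$$
This is an admissible function of polynomial length, since $\Gamma$ and $\kappa$ are fixed. By Lemma 7, the product in parentheses is at most $\exp(-\kappa\sum_j\varphi(\eta_j))\le \exp(-\varphi(h))$. With (10), this gives
$$\Phi\le F(x)\quad\text{for all positive values of the variables.}$$

For equality, fix $x$ and a large $T$. Give $\lambda$ and the variables of $\Gamma$ the values (8). At every other gate set $u=u'=T$. Solve the equations $\rho_j=1$ in order of creation; each determines one new variable. At the resulting point $\pi_T$, we have $\Phi=F(x)$.

At a sum node, $w=T^2a/b$ with $a,b$ independent of $T$. So Proposition 6(b) applies to $\pi_T$ for large $T$, and the limiting value of $B$ tends to 1 as $T\to\infty$.

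Let $R$ be the ratio attached to $\Phi$ by Proposition 6(a). Let $\xi$ consist of the coordinates of $\theta$ belonging to the input registers. Then (i) holds, and a diagonal sequence gives (ii). Every step of the construction takes polynomial time. ∎

## 7. Consequences

We use the tropical criterion from [SG, §3]. A quotient of polynomials with positive coefficients is unbounded on the positive orthant if and only if it tends to infinity along some curve $(t^{g_1},t^{g_2},\dots)$ as $t\to\infty$.

### Proof of Corollary 3

**(a)** A finite supremum of a ratio is algebraic by the Tarski–Seidenberg theorem.

Conversely, let $c>0$ be algebraic, with minimal polynomial $m$. Choose $b\in\mathbb Q[t]$ with $bm'\equiv1\pmod m$, and put $h=t-bm-Cm^2$. For a large integer $C$, we have $h(c)=c$, $h'(c)=0$ and $h''(c)<0$. Choose rationals $c_0<c<c_1$ such that $h$ is positive on $[c_0,c_1]$ and has maximum $c$ there.

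The function $F(x)=h\big((c_0+c_1x)/(1+x)\big)$ has supremum $c$ on $x>0$. It equals $P(x)/(1+x)^{\deg h}$, where $P\in\mathbb Q[x]$ is positive on $[0,\infty)$. By Pólya's theorem, $(1+x)^jP$ has positive coefficients for large $j$. So $F$ is given by a formula, and Theorem 2 applies.

**(b)** Apply Theorem 2 to $F_1=1/(1+x)$, $F_2=x/(1+x)$ and $F_3=2$. For $0<a<1$ and $c\ge0$,
$$\sup R_1^{1-a}R_2^aR_3^c=2^ca^a(1-a)^{1-a}.$$
This remains true for all larger $n$. In this affine family of exponent vectors, the valid inequalities are exactly those with
$$c\le-a\log_2a-(1-a)\log_2(1-a).$$
This region is not semialgebraic. Its rational points are dense in it, so finite generation would force it to be polyhedral.

**(c)** Apply Theorem 2 to $F=8x^2/(2+x^2)^2$. This function has maximum 1, attained only at $x=\sqrt2$, and it tends to 0 at $0$ and $\infty$. Thus $\sup R=1$.

Suppose that $R^j=P/Q$ in the face weights, where $Q-P$ has nonnegative coefficients. Either $Q=P$, or $Q/(Q-P)$ is unbounded. In both cases, $R\to1$ along some curve of weights $(t^{g_1},t^{g_2},\dots)$. Then $R\le F(\xi)$ forces $\xi\to\sqrt2$. But $\xi$ is a quotient of polynomials with positive integer coefficients in the weights. Its limit along this curve is rational or infinite, a contradiction. ∎

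### Proof of Theorem 4

**Boundedness is in coNP.** The set $\mathrm{TP}_n$ is parametrized by $n^2$ positive edge weights in an acyclic planar network. Each minor is the sum of the weights of the corresponding vertex-disjoint path families [FZ].

By the tropical criterion, $R$ is unbounded exactly when there are additive edge weights with the following property: the maximum family weights for the numerator minors have a larger sum than those for the denominator minors.

Fix maximizing families for the numerator. After rescaling, the condition becomes a system of inequalities of the form "linear form $\ge1$", in $n^2$ unknowns with polynomially bounded integer coefficients. A feasible system of this kind has a rational solution of polynomial bit size. Such a solution certifies unboundedness, since each maximum can be computed by minimum-cost flow.

**Boundedness is coNP-hard.** Given a 3-CNF instance, give its literals $\ell$ the values $x_\ell=x_i$ or $1/x_i$, according to sign. Put
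$$F=\Big(\sum_{\text{clauses }C}\Big(\sum_{\ell\in C}x_\ell\Big)^{-1}\Big)^{-1}.$$
If the instance is satisfiable, take $x_i=t^{\pm1}$ according to a satisfying assignment. Then $F\to\infty$ as $t\to\infty$. Otherwise, for every $x$ some clause has all its literals at most 1, so $F\le3$. Apply Theorem 2.

**Validity is in $\forall\mathbb R$.** Total positivity is equivalent to positivity of the $n^2$ initial minors [FZ]. Determinants have division-free arithmetic circuits of polynomial size. So $R\le1$ is expressed by a universal sentence of polynomial length.

**Validity is $\forall\mathbb R$-hard.** It is $\exists\mathbb R$-complete to decide whether a system of equations of the forms $x_i=1$, $x_i+x_j=x_l$, $x_ix_j=1$ has a solution in $[1/2,2]^d$ [AAM]. Let $Q(x)$ be the sum of the squared residuals of such a system. By the bound of [JPT] on nonzero minima, if there is no solution then $Q\ge2^{-2^L}$ on the box. Here $L$ is an explicit polynomial in the input size.

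We use the standard repeated-squaring device. Put $t_0=1/4$, introduce variables $t_1,\dots,t_L\in[0,1/4]$, and set $e_i=t_i-t_{i-1}^2$. Define
$$P=Q+8\sum_ie_i^2-t_L^2 .$$
Let $\tau_i=4^{-2^i}$. If the system has a solution, taking $t_i=\tau_i$ gives $P=-\tau_L^2<0$.

In general, $|t_i-\tau_i|\le|e_i|+\frac12|t_{i-1}-\tau_{i-1}|$. So $t_L\le\tau_L+2\max|e_i|$, and hence $P\ge Q-2\tau_L^2$. If the system has no solution, it follows that $P\ge0$ on the box.

Write $32P=P_+-P_-$, where $P_\pm$ have nonnegative integer coefficients. These coefficients are polynomially bounded, and the degrees are at most 4. Parametrize the interior of the box by $x_i=(1+4s_i)/(2+2s_i)$ and $t_i=s_i'/(4+4s_i')$, with $s_i,s_i'>0$.

Then $F=(1+P_-)/(1+P_+)$ has a formula of polynomial size. It is at most 1 everywhere exactly when the system has no solution. Apply Theorem 2. ∎

## 8. Principal minors

We now prove Theorem 1(b). Principal minors do not satisfy (P3), so the gates of Section 4 are unavailable. We replace them by a dimension count.

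For $A\in\mathrm{TP}_N$ and $k$-subsets $I$, put $f_A(I)=\det A_{I,I}$.

**Lemma 8.**

*(a) The function $f_A$ is a Monge function.*

*(b) For every nonnegative $k\times N$ matrix $V$, the function $I\mapsto[I]_V^2$ is a limit of positive multiples of functions $f_A$.*

*Proof.* Part (a) is a case of the inequalities of [FGJ, Sk]; here is a short proof. Under (P1), the six minors in (1) involve eight varying columns of a positive $N\times2N$ matrix. Number these $1,\dots,8$ and suppress the common columns. The claims become
$$[2358][1467]\le[1357][2468],\qquad[1256][3478]\le[1357][2468].$$
The first is log-supermodularity, as in Lemma 5, for the groups $\{1,2\},\{3,4\},\{5,6\},\{7,8\}$. Condition (1) is invariant under cyclic shifts of the order. So the second follows in the same way from the groups $\{2,3\},\{4,5\},\{6,7\},\{8,1\}$.

For (b), take the orthogonal complement of the row space of $V$, negate alternate columns, and reverse the column order. With a suitable basis, this gives a matrix $V^*$ whose maximal minor on $\{N+1-i:i\notin I\}$ is $[I]_V$. The block-diagonal $N\times2N$ matrix $V^*\oplus V$ is nonnegative. Apply (P2) and (P1) to it. ∎

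### A block with constrained signals

For $a_1,\dots,a_9>1$, let
$$G=1+\mathrm L(1,a_1)\cdots\mathrm L(1,a_9).$$
Its choices correspond to subsets $U\subseteq\{1,\dots,9\}$. Its signals are $1+a^U$, where $a^U=\prod_{j\in U}a_j$.

Suppose that $G$ is block $i$ of a frame $V$ of any size. For $f=f_A$, put $g_i(U)=\log X_i(U)$. For $f=[\,\cdot\,]_V^2$, the corresponding vector is
$$\ell(U)=2\log\big((1+a^U)/2\big).$$
Both vectors vanish at $U=\emptyset$.

**Lemma 9.** *One can choose $a_1,\dots,a_9>1$ and $\delta,C>0$, independently of the frame, so that for all $A$ and all $t\ge0$,*
$$\|g_i-t\ell\|_\infty\ge\delta t-C.$$

*Proof.* Let $K$ consist of $q$ and the least choices in the other blocks. Take the Schur complement of $A_{K,K}$, and restrict it to $p$, $r$ and the 18 columns in the groups of $G$. The 511 numbers $X_i(U)$ with $U\ne\emptyset$ are ratios of principal minors of this $20\times20$ matrix.

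They are therefore values of fixed rational functions of 400 variables. Hence they satisfy a fixed nonzero polynomial equation, which does not depend on the frame or on the $a_j$.

At any positive solution of this equation, the two terms of largest absolute value are within a constant factor of each other. So there are a constant $C'$ and a fixed finite set $\mathcal H$ of nonzero vectors in $\mathbb Z^{511}$ such that $|h\cdot g_i|\le C'$ for some $h\in\mathcal H$.

The polynomials $1+a^U$ with $U\neq\emptyset$ are distinct and irreducible. So we can choose the $a_j>1$ such that $h\cdot\ell\ne0$ for every $h\in\mathcal H$. The lemma now follows from
$$t\,|h\cdot\ell|\le C'+\|h\|_1\|g_i-t\ell\|_\infty.\qquad∎$$

### Proof of Theorem 1(b)

Choose $m$ with $2^{-20}\delta\sqrt m\ge5$, and let $L=m\lceil\max_U\ell(U)\rceil$. Take the frame $V$ with $m$ copies of $G$ and $L$ copies of $\mathrm L(1,\exp(1/2))$.

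Let $f=f_A$. Let $t$ be the mean of $\log X_j(\mathrm{high})$ over the $L$ line blocks. By Lemma 5, $t\ge0$.

Draw a random choice $J$ as follows. Choose $U_1,\dots,U_m$ independently and uniformly. Then take the high column in a uniformly random set of exactly $L-\lfloor\sum_i\ell(U_i)\rfloor$ line blocks, and the low column in the others. Define
$$W=4t-\mathbb E\log\frac{S(J)^2}{Y(J)}-\log B_0 .$$
The probabilities are rational and do not depend on $A$. So a positive integer multiple of $W$ is the logarithm of a degree-zero ratio of $k\times k$ principal minors. It remains to show that $W$ is bounded above and takes a positive value.

*$W$ is bounded above.* Put $\zeta_i=g_i(U_i)-t\ell(U_i)$ and $c=\log Y(o)+Lt$. Condition on $U_1,\dots,U_m$. The conditional expectation of $\log\big(Y(o)\prod X_j(J_j)\big)$, with the product over all blocks, is within $t$ of $c+\sum\zeta_i$.

Since $S\ge\max(1,Y)$, Lemma 5 and Jensen's inequality give
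$$\mathbb E\log\frac{S^2}{Y}\ \ge\ \mathbb E|\log Y|\ \ge\ \mathbb E\Big|c+\sum_i\zeta_i\Big|-t-\log B_0.\tag{11}$$

Let $\zeta_i'$ be independent copies of the $\zeta_i$. The differences $\zeta_i-\zeta_i'$ are independent and symmetric. By (3) and Cauchy–Schwarz,
$$\mathbb E\Big|c+\sum_i\zeta_i\Big|\ \ge\ \frac12\,\mathbb E\Big|\sum_i(\zeta_i-\zeta'_i)\Big|\ \ge\ \frac1{2\sqrt{3m}}\sum_i\mathbb E|\zeta_i-\zeta_i'|.$$
The function $g_i-t\ell$ is defined on $2^9$ points and vanishes at one of them. Hence $\mathbb E|\zeta_i-\zeta_i'|\ge2^{-18}\|g_i-t\ell\|_\infty$. By Lemma 9,
$$\mathbb E\Big|c+\sum_i\zeta_i\Big|\ \ge\ 2^{-20}\sqrt m\,(\delta t-C)\ \ge\ 5t-2^{-20}C\sqrt m.$$
With (11), this gives $W\le2^{-20}C\sqrt m$ for every $A$.

*$W$ takes a positive value.* Evaluate $W$ at $f=[\,\cdot\,]_V^2$, with $\lambda_0$ chosen so that $Y(o)=\exp(-L)$. By (5), every value of $f$ involved is nonzero, $t=1$ and $B_0=1$. Moreover, for each $J$ that can be drawn,
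$$\log Y(J)=\sum_i\ell(U_i)-\Big\lfloor\sum_i\ell(U_i)\Big\rfloor\in[0,1),\qquad S=(1+\sqrt Y)^2 .$$
Thus $S^2/Y\le(2\cosh\frac14)^4<\exp(3)$, and so $W>1$. By Lemma 8(b) and continuity, $W>1$ for some totally positive $A$. ∎
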